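\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Flows singular only on the wall]{Non-unique Navier--Stokes flows that are singular only on the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite-energy weak solutions of the unforced three-dimensional Navier--Stokes equations with the no-slip condition are not unique, even among solutions that are smooth everywhere inside the fluid. In any smooth bounded domain, every classical solution branches into infinitely many weak solutions whose singular set lies in the boundary and has zero length at each time. There are also nonzero steady solutions of this kind. The proof glues small steady flows along the wall in weighted $L^\infty$ spaces and relies on a logarithmic resonance at third order.

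The same construction shows that every smooth flow that slips along the wall is a limit of such no-slip solutions, and that every smooth Euler flow is a strong vanishing viscosity limit of them.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about weak solutions of the Navier--Stokes equations with the no-slip condition,
\begin{equation}\label{NS}
\begin{cases}
\p_tu-\nu\Delta u+\dv(u\otimes u)+\nabla p=f,\quad \dv u=0 &\text{in }\Omega\times(0,T),\\
u=0&\text{on }\p\Omega\times(0,T).
\end{cases}
\end{equation}
Here $\Omega\subset\R^3$ is a bounded domain with smooth boundary, $\nu>0$, and $f$ is smooth. We write $Q=\overline\Omega\times[0,T]$, $\delta(x)=\dist(x,\p\Omega)$, and $n$ for the inner unit normal. Let $H$ be the $L^2$ closure of the smooth, compactly supported, divergence-free fields, and let
\[
\cT=\{\phi\in C^\infty(\overline\Omega;\R^3):\ \dv\phi=0,\ \phi|_{\p\Omega}=0\}.
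\]
A \emph{weak solution} is a field $u\in C([0,T];H)$ such that, for all $\phi\in\cT$ and $t\in[0,T]$,
\begin{equation}\label{weak}
\int_\Omega (u(t)-u(0))\cdot\phi=\int_0^t\!\!\int_\Omega\big(\nu\,u\cdot\Delta\phi+u\otimes u:\nabla\phi+f\cdot\phi\big).
\end{equation}
This is the usual very weak formulation \cite{Am,FGS,LM}. Since $\p_n\phi$ need not vanish, \eqref{weak} contains the boundary condition. It excludes any slip, including one carried by a singular measure.

\subsection{Singularities on the wall}

Weak solutions are unique in the Serrin classes \cite{Am,FGS,LM}. Buckmaster and Vicol \cite{BV} showed that they are not unique in $C_tL^2_x$ on the torus, and Miao, Nie and Ye \cite{MNY} extended this to the whole space and to bounded domains. Steady examples are given in \cite{Luo,CL0,Zh}, and the two-dimensional case was treated very recently in \cite{2D}. In these constructions the singularities are placed in the bulk of the fluid.

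In view of the partial regularity of suitable solutions \cite{CKN}, one asks how small the singular set of a non-unique solution can be. Buckmaster, Colombo and Vicol \cite{BCV} and Cheskidov and Luo \cite{CL} made the set of singular times small. Other examples are singular at a single time, or start from a singular datum or force \cite{ABC,CDP,CP,HQSZ,HWY}. In all of them, as in the recent blow-up with smooth forcing (see \cite{LR}), something is singular inside the fluid. To our knowledge it has remained open whether this is necessary, that is, whether a weak solution with smooth data that is smooth in the interior must be the classical one. We show that it need not be.

\begin{defn}
A weak solution $u$ is \emph{almost classical} if there is a compact set $\Sigma\subset\p\Omega\times[0,T]$ such that
\begin{itemize}
\item $u\in C^\infty(Q\setminus\Sigma)$, and $u=0$ on $(\p\Omega\times[0,T])\setminus\Sigma$;
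\item $\cH^1(\{x:(x,t)\in\Sigma\})=0$ for every $t\in[0,T]$.
\end{itemize}
\end{defn}

\begin{thm}[Non-uniqueness]\label{thm:1}
Let $v\in C^\infty(Q)$ solve \eqref{NS} with $f=0$; for instance, $v=0$. Let $\Gamma\subset\p\Omega$ be nonempty and relatively open, $0<t_0<T$, and $\kappa>0$. Then there are infinitely many almost classical weak solutions $u$, with $f=0$, such that
\[
u=v\ \text{ for }t\le t_0,\qquad \Sigma\subset\Gamma\times(t_0,T],\qquad |u-v|\le\kappa/\delta .
\]
\end{thm}

\begin{thm}[Steady solutions]\label{thm:2}
For $\Gamma$ and $\kappa$ as above, there is a nonzero time-independent weak solution $u\in H$, with $f=0$ and $|u|\le\kappa/\delta$, which is smooth on $\overline\Omega\setminus\Sigma_0$ and vanishes on $\p\Omega\setminus\Sigma_0$. Here $\Sigma_0\subset\Gamma$ is compact and $\cH^1(\Sigma_0)=0$.
\end{thm}

\begin{remark}
These solutions satisfy the local energy equality everywhere in $\Omega$. They are not Leray--Hopf solutions: by weak--strong uniqueness, a Leray--Hopf solution in Theorem \ref{thm:1} would coincide with $v$.
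\end{remark}

\subsection{The no-slip condition and the inviscid limit}

Both theorems come from a flexibility property of the boundary condition. A \emph{slip flow} is a field $v\in C^\infty(Q)$ that solves the first line of \eqref{NS} and satisfies $v\cdot n=0$ on $\p\Omega$. Its \emph{slip} is $g=v|_{\p\Omega\times[0,T]}$, and we put
\[
[g]=\max_{t}\|g(t)\|_{L^1(\p\Omega)} .
\]
A slip flow satisfies \eqref{weak} with the additional term
\begin{equation}\label{defect}
\nu\int_0^t\!\!\int_{\p\Omega}g\cdot\p_n\phi
\end{equation}
on the right-hand side.

\begin{thm}[Flexibility]\label{thm:3}
For every $\kappa>0$ there is $C=C(\Omega,\kappa)$ with the following property. Let $v$ be a slip flow whose slip $g$ vanishes for $t\le t_0$, where $t_0>0$. Then there are almost classical weak solutions $u^j$, with the same force as $v$, such that
\begin{enumerate}
\item $u^j=v$ for $t\le t_0$;
\item $u^j\to v$ in $C^\infty_{\rm loc}(Q\setminus\supp g)$, and the set $\Sigma$ of $u^j$ lies within distance $2/j$ of $\supp g$;
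\item $\max_t\|u^j-v\|_{L^2(\Omega)}^2\le C\nu[g]$ and $|u^j-v|\le\kappa\nu/\delta$.
\end{enumerate}
\end{thm}

The hypothesis on $g$ only serves to preserve the initial datum. For a general slip flow, one first extends $v$ and $f$ to negative times. The energy bound in (3) is optimal up to the constant; see Remark \ref{rem:sharp}.

It is a classical problem whether no-slip solutions converge to a smooth Euler flow as $\nu\to0$ \cite{Kato}. On the torus, Euler flows are limits of weak solutions that are singular in the bulk \cite{BV}. Theorem \ref{thm:3} gives a version with a wall and without interior singularities.

\begin{thm}[Inviscid limit]\label{thm:4}
Let $v\in C^\infty(Q)$ solve the unforced Euler equations with $v\cdot n=0$. For every small $\nu>0$ there is an almost classical weak solution $u^\nu$, with $f=0$, such that
\[
\max_{t\in[0,T]}\|u^\nu(t)-v(t)\|_{L^2(\Omega)}\le C\nu^{1/2},
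\]
where $C$ does not depend on $\nu$.
\end{thm}

The initial datum of $u^\nu$ is part of the construction, and we make no claim about Leray--Hopf solutions.

Our scheme is a convex integration in the spirit of \cite{DS,BV}. However, the error to be removed is the boundary value, and every approximation solves the equations exactly. Replacing a smooth datum by many small patches of critical size is familiar from homogenization \cite{CM}. The fact that Reynolds stresses near a wall produce an effective slip underlies steady streaming \cite{Ra}, and the planar limit of our building block is related to the Jeffery--Hamel flows in a half-plane \cite{Fr}. For scalar equations, logarithmically corrected singularities in a critical dimension go back to Aviles \cite{Av} and Pacard \cite{Pa}, and weak solutions singular only on the boundary were built by del Pino, Musso and Pacard \cite{DMP}. As in Chan and DelaTorre \cite{CD}, we work in weighted $L^\infty$ spaces and obtain the positivity of the linearized operator from Hardy's inequality.

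Section \ref{sec:not} collects the scalings, the weighted estimates and two explicit Stokes flows. Section \ref{sec:block} constructs the building block. In Section \ref{sec:glue} we glue the blocks and prove Theorems \ref{thm:3}, \ref{thm:1} and \ref{thm:2}. Section \ref{sec:inv} treats the inviscid limit. The sign on which the construction depends is computed in Appendix \ref{app}.

\section{Scaling and function spaces}\label{sec:not}

The substitution $u(x,t)=\nu\tilde u(x,\nu t)$ reduces Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} to the case $\nu=1$. We assume $\nu=1$ until Section \ref{sec:inv}.

\subsection{A concentrated slip}

A slip of size $\eps/r$ on a patch of radius $r$ has Reynolds number $\eps$. Its $L^1$ norm is of order $\eps r$, and it drives a flow with kinetic energy of order $\eps^2r$. Hence a slip of total mass $m$ can be moved onto arbitrarily small patches with $\sum r_i\approx m/\eps$, at an energy cost of about $\eps m$. This is why dimension one is critical.

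Seen from afar, a patch acts through its own mass and through the Reynolds stress of the flow that it drives. If the second contribution reinforces the first, then a smaller slip produces the same interior flow, and we can iterate. For a slip in a fixed direction the quadratic contribution vanishes. The cubic one grows logarithmically with the aspect ratio of the patch, and it has the favourable sign.

\subsection{Weighted estimates}

Let $D$ be either $\Omega$ or $\R^3_+=\{x_3>0\}$. In this section and the next, $n$ and $\delta$ refer to $D$, and constants are chosen to work for both domains. We write $(\nabla\phi)_{ij}=\p_j\phi_i$. Let $V(D)$ be the space of divergence-free fields in $\dot H^1_0(D)$. Smooth compactly supported divergence-free fields are dense in it \cite[Chapter III]{Ga}, and Hardy's inequality reads
\begin{equation}\label{hardy}
\|z/\delta\|_{L^2}\le C_H\|\nabla z\|_{L^2},\qquad z\in V(D).
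\end{equation}

For $F\in L^2(D)$ define $\cK F\in V(D)$ by $\int\nabla\cK F:\nabla\phi=\int F:\nabla\phi$ for all $\phi\in V(D)$. Let $h$ be a smooth, compactly supported, tangential field on $\p D$. Extend $h$ and $n$ constantly along normals, and let $\chi$ be a cut-off function of $\delta$ that equals $1$ near the wall. Then
\begin{equation}\label{ext}
Eh=\curl(\chi\,\delta\,h\times n)
\end{equation}
is divergence-free and equals $h$ on $\p D$. Let $Sh$ minimize the Dirichlet integral in $Eh+V(D)$. This is the Stokes flow with boundary value $h$.

We use two known facts about the Stokes system. First, its Green tensor $G$ satisfies
\begin{equation}\label{green}
|\nabla_yG(x,y)|\le C\min\{|x-y|^{-2},\ \delta(x)|x-y|^{-3}\}.
\end{equation}
See \cite[Section 4]{GZ} for $\Omega$ and \cite[Section IV.3]{Ga} for $\R^3_+$. The second bound follows from $|\nabla_x\nabla_yG|\le C|x-y|^{-3}$ and the vanishing of $G$ for $x\in\p D$. For bounded $F\in L^2$ and for $h$ as above,
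\[
\cK F(x)=\int_D\nabla_yG(x,y):F(y)\,dy,\qquad Sh(x)=\int_{\p D}\p_{n(y)}G(x,y)\,h(y)\,d\sigma(y).
\]
No pressure kernel appears in the second formula, because $h\cdot n=0$.

Second, let $B'\Subset B$ be concentric balls. Suppose that $Z$ is divergence-free, $-\Delta Z+\nabla q=\Phi$ in $B\cap D$, and $Z=0$ on $B\cap\p D$. Then, for $m\ge0$ and $2\le p<\infty$,
\begin{equation}\label{local}
\|Z\|_{W^{m+1,p}(B'\cap D)}\le C\big(\|\Phi\|_{W^{m-1,p}(B\cap D)}+\|Z\|_{L^2(B\cap D)}\big).
\end{equation}
See \cite[Sections IV.4 and IV.5]{Ga} and \cite{Kang}.

For $x_0\in\p D$ and $r>0$, set
\[
\omega(x)=\omega_{x_0,r}(x)=\frac{r\,(r+\delta(x))}{(r+|x-x_0|)^3},\qquad \|U\|_{x_0,r}=\sup_D\frac{|U|}{\omega},
\]
and let $X_{x_0,r}$ be the corresponding weighted $L^\infty$ space. Since $\delta(x)\le|x-x_0|$,
\begin{equation}\label{om}
\omega\le\frac{r}{(r+|x-x_0|)^2},\qquad \delta\,\omega\le1,\qquad\int_D\omega^2\le Cr .
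\end{equation}

\begin{lem}[Weighted estimates]\label{lem:w}
There is $C_0$, independent of $x_0$ and $r$, such that
\[
\|Sh\|_{x_0,r}\le C_0\,r\|h\|_{L^\infty},\qquad \|\cK(U\otimes U')\|_{x_0,r}\le C_0\|U\|_{x_0,r}\|U'\|_{x_0,r}
\]
whenever $\supp h\subset\overline B_r(x_0)$ and $U,U'\in X_{x_0,r}$.
\end{lem}

\begin{proof}
Let $d=|x-x_0|$. If $d\le2r$, then $\omega(x)\ge c/r$, and both bounds follow from \eqref{green} and
\[
\int_{\p D}\frac{\delta(x)}{|x-y|^3}\,d\sigma(y)\le C,\qquad\int_D\frac{\omega(y)^2}{|x-y|^2}\,dy\le\frac Cr .
\]
If $d>2r$, then $\omega(x)\ge c\,r(r+\delta(x))d^{-3}$, while $|Sh(x)|\le Cr^2\delta(x)d^{-3}\|h\|_{L^\infty}$. In the integral of $|\nabla_yG|\,\omega^2$, the region $|x-y|\ge d/2$ contributes at most $Cr\delta(x)d^{-3}$. On the remaining region $\omega^2\le Cr^2d^{-4}$, so it contributes at most $Cr^2d^{-3}$.
\end{proof}

We fix $\eps_0\in(0,\frac12]$ such that $C_0^2\eps_0\le\frac1{16}$ and $C_0C_H\eps_0\le\frac1{100}$.

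\subsection{Two explicit Stokes flows}

In $\R^3_+$ write $y=x_3$, and take the Fourier transform in $(x_1,x_2)$ with dual variable $\xi=k(c,s)$, where $k=|\xi|$. Thus $\nabla=(ikc,iks,\p_y)$. Define
\begin{align}
\mathbf a(\xi,y)&=\big(1-c^2ky,\ -csky,\ -icky\big)e^{-ky},\label{a}\\
\mathbf d(\xi,y)&=\Big[\Big(-\frac{icy^2}{4},\ \frac{isy}{4k},\ 0\Big)+\Big(\frac{s^2y^2}{8}-\frac{c^2ky^3}{12}\Big)(-ic,-is,1)\Big]e^{-ky}.\label{d}
\end{align}

\begin{lem}[Symbols]\label{lem:sym}
Both fields are divergence-free, $\mathbf a(\xi,0)=e_1$ and $\mathbf d(\xi,0)=0$. Moreover,
\[
-\Delta\mathbf a+\nabla(-2ikc\,e^{-ky})=0,\qquad-\Delta\mathbf d+\nabla\boldsymbol\pi=\mathbf a_3e_1+\mathbf a_1e_3,
\]
where $\boldsymbol\pi=\frac1k\big(\frac{ky}2-\frac{c^2k^2y^2}2-\frac{s^2}4-\frac12\big)e^{-ky}$.
\end{lem}

\begin{proof}
Substitute, using $c^2+s^2=1$ and the identities
\[
-\Delta(Pe^{-ky})=(2kP'-P'')e^{-ky},\qquad \nabla(Pe^{-ky})=(ikcP,\ iksP,\ P'-kP)e^{-ky},
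\]
which hold for any polynomial $P(y)$.
\end{proof}

\section{Construction of the building block}\label{sec:block}

\subsection{General strategy}

We first solve the steady equations with a small slip supported on one patch. In the half-space we attach to this solution a vector $M$, its effective slip, and we show that $|M|$ can exceed the $L^1$ norm of the actual slip. We then realize every value of $M$ by a smooth family of data, and transplant the family to $\p\Omega$.

\subsection{The steady solution}

Consider
\begin{equation}\label{steady}
-\Delta W+\dv(W\otimes W)+\nabla q=0,\quad\dv W=0\ \text{ in }D,\qquad W=h\ \text{ on }\p D .
\end{equation}
By Lemma \ref{lem:w}, the equation $W=A+\cK(W\otimes W)$ has a solution $W=\Psi(A)$ in $X_{x_0,r}$, given by a convergent power series when $\|A\|_{x_0,r}<1/(4C_0)$. On the ball of half this radius, all derivatives of $\Psi$ are bounded independently of $x_0$ and $r$, and
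\begin{equation}\label{Psi}
\|\Psi(A)\|_{x_0,r}\le2\|A\|_{x_0,r},\qquad\Psi(A)=A+\cK(A\otimes A)+O(\|A\|_{x_0,r}^3).
\end{equation}

\begin{lem}[Existence and uniqueness]\label{lem:W}
Let $h$ be smooth, tangential and supported in $\overline B_r(x_0)$, with $r|h|\le\eps\le\eps_0$. Then $W[h]:=\Psi(Sh)$ is a smooth solution of \eqref{steady} with $|W[h]|\le2C_0\eps\,\omega_{x_0,r}$. It is the only solution with $W-Sh\in V(D)$ and $\delta|W|\le1/(4C_H)$.
\end{lem}

\begin{proof}
The bound follows from Lemma \ref{lem:w} and \eqref{Psi}. Smoothness up to the boundary follows from \eqref{local}, applied to $W-Eh$. If $W$ and $W'$ lie in the stated class, test the difference of their equations with $Z=W-W'$. By \eqref{hardy},
\[
\|\nabla Z\|_{L^2}\le\|Z\otimes W+W'\otimes Z\|_{L^2}\le\tfrac12\|\nabla Z\|_{L^2}. \qedhere
\]
\end{proof}

In particular, $W[h]$ does not depend on the choice of $x_0$ and $r$.

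\subsection{The effective slip}

\begin{defn}
Let $D=\R^3_+$, let $\gamma\in C_c^\infty(\R^2;\R^2)$ be as in Lemma \ref{lem:W}, and let $W=W[\gamma]$. The \emph{effective slip} of $\gamma$ is
\[
M(\gamma)=\int_{\R^2}\gamma+\int_{\R^3_+}W_3\,(W_1,W_2)\ \in\R^2 .
\]
\end{defn}

For $\lambda>0$ and a rotation $O$ of $\R^2$, put $\gamma^{\lambda,O}(x)=\lambda^{-1}O\gamma(O^{-1}x/\lambda)$. By uniqueness,
\begin{equation}\label{scale}
M(\gamma^{\lambda,O})=\lambda\,OM(\gamma),\qquad\|\gamma^{\lambda,O}\|_{L^1}=\lambda\|\gamma\|_{L^1}.
\end{equation}

\begin{lem}[Gain]\label{lem:gain}
There is a smooth function $0\le\rho\le1$, supported in the unit disc, such that $|M(\eps\rho e_1)|>\|\eps\rho e_1\|_{L^1}$ for all small $\eps>0$.
\end{lem}

\begin{proof}
For $\rho\in C_c^\infty(\R^2)$ let
\begin{equation}\label{J}
A=S(\rho e_1),\qquad B=\cK(A\otimes A),\qquad J(\rho)=\int_{\R^3_+}(A_3B_1+A_1B_3).
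\end{equation}
By Lemma \ref{lem:sym}, $\hat A=\hat\rho\,\mathbf a$. Since $\mathbf a_1$ is real and $\mathbf a_3$ is imaginary, Plancherel's identity gives $\int A_1A_3=0$. Hence, by \eqref{Psi} and \eqref{om},
\[
M(\eps\rho e_1)\cdot e_1=\eps\int\rho+\eps^3J(\rho)+O(\eps^4).
\]
Proposition \ref{prop:log} provides $\rho\ge0$ with $J(\rho)>0$. The sign of $J$ is unchanged by dilations and by multiplication with positive constants, so $\rho$ can be normalized as stated.
\end{proof}

\begin{lem}[A family of data]\label{lem:fam}
Let $\eps\in(0,\eps_0]$. There are $\theta\in(0,1)$ and $C_1>0$ such that, for each $\tau>0$, there is a family $\gamma_a\in C_c^\infty(\R^2;\R^2)$, $a\in\R^2$, jointly smooth in $(a,x)$, with
\[
\gamma_0=0,\qquad M(\gamma_a)=a,\qquad\|\gamma_a\|_{L^1}\le\theta|a|+\tau,
\]
and
\[
\supp\gamma_a\subset\overline B_{R(a)},\qquad R(a)|\gamma_a|\le\eps/2,\qquad\text{where } R(a)=\max\{C_1|a|,\tau\}.
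\]
\end{lem}

\begin{proof}
By \eqref{scale} we may take $\tau=1$. Let $\gamma_*=\eps'\rho e_1$, with $\eps'$ much smaller than $\eps$, and put
\[
m=|M(\gamma_*)|\le C\eps',\qquad\theta=\|\gamma_*\|_{L^1}/m<1,\qquad C_1=1/m .
\]
For $a\ne0$ let $\gamma_a^*=\gamma_*^{\lambda,O}$, where $\lambda=|a|/m$ and $O$ is the rotation with $\lambda OM(\gamma_*)=a$. For $\lambda\ge1$ we set $\gamma_a=\gamma_a^*$, which has all the required properties.

For $\lambda<1$, take a cut-off $\zeta$ with $\zeta=0$ on $[0,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$, and set
\[
\gamma_a=\zeta(\lambda)\gamma_a^*+b\,\rho\Big/\!\int\rho,\qquad b\in\R^2 .
\]
The first term is supported in the closed unit disc and bounded by $4\eps'$. On small data supported there, $N(\gamma)=M(\gamma)-\int\gamma$ is smooth with respect to the sup norm, with $|N(\gamma)|\le C\|\gamma\|_{L^\infty}^2$ and $\|N'(\gamma)\|\le C\|\gamma\|_{L^\infty}$. The condition $M(\gamma_a)=a$ reads
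\[
b=a-\zeta(\lambda)\int\gamma_a^*-N(\gamma_a).
\]
For small $\eps'$ this is a contraction on a ball $|b|\le C\eps'$, and its solution is smooth in $a$. By uniqueness, $b=0$ when $a=0$ and when $\frac12\le\lambda<1$. So the two definitions match smoothly. Finally, for $\lambda<1$ we have $|\gamma_a|\le C\eps'\le\eps/2$, and therefore $\|\gamma_a\|_{L^1}\le1$.
\end{proof}

\subsection{The curved wall}

Fix $\eps$, $\tau$ and the family $\gamma_a$. For $x_0\in\p\Omega$, identify the tangent plane at $x_0$ with $\R^2$ by an orthonormal basis. Let $\Pi_x$ be the orthogonal projection onto the tangent plane at $x$. For small $s>0$ define
\[
h_{x_0,s,a}(x)=s^{-1}\,\Pi_x\,\gamma_a\big(s^{-1}\Pi_{x_0}(x-x_0)\big)
\]
for $x\in\p\Omega$ near $x_0$, and extend it by zero. With $r=2sR(a)$, this field is supported in $B_{3r/4}(x_0)$ and bounded by $\eps/r$. Also,
\begin{equation}\label{hL1}
\|h_{x_0,s,a}\|_{L^1(\p\Omega)}=s\big(\|\gamma_a\|_{L^1}+o(1)\big).
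\end{equation}
Here and in the next lemma, $s\to0$, and all estimates are uniform in $x_0$, in the basis, and in $a$ ranging over a bounded set.

\begin{lem}[Block on the wall]\label{lem:curved}
The solution $W=W[h_{x_0,s,a}]$ in $\Omega$ depends smoothly on $a$, and
\begin{equation}\label{Wa}
|W|\le2C_0\eps\,\omega_{x_0,r},\qquad|\p_a^mW|\le C^{(m)}\omega_{x_0,r}\quad(m\ge1).
\end{equation}
For each $\phi\in\cT$,
\begin{equation}\label{far}
-\int_\Omega W\cdot\Delta\phi=s\big(a\cdot\p_n\phi(x_0)+o(1)\big).
\end{equation}
\end{lem}

\begin{proof}
Write $h=h_{x_0,s,a}$. For nearby values of $a$ the supports stay in $B_r(x_0)$, and $r|\p_a^mh|$ is bounded. So \eqref{Wa} follows from Lemmas \ref{lem:w} and \ref{lem:W} and the bounds on the derivatives of $\Psi$.

Testing \eqref{steady} with $\phi$ gives
\begin{equation}\label{test}
-\int_\Omega W\cdot\Delta\phi=\int_{\p\Omega}h\cdot\p_n\phi+\int_\Omega W\otimes W:\nabla\phi .
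\end{equation}
It suffices to prove \eqref{far} along a subsequence of any sequence $s\to0$ for which $x_0$, the basis and $a$ converge. Let $a\to a_\infty$. Use coordinates $x=x_0+sy$, rotated so that $n(x_0)=e_3$, and put $\widetilde W(y)=sW(x)$. The rescaled domains converge smoothly to $\R^3_+$ on compact sets, and $|\widetilde W|\le C(1+|y|)^{-2}$.

Take the cut-off in \eqref{ext} at scale $s$. The rescaled fields $\widetilde{Eh}$ then have uniformly bounded supports and converge smoothly to $E\gamma_{a_\infty}$. The inequality
\[
\|\nabla W\|_{L^2}\le\|\nabla Eh\|_{L^2}+\|W\otimes W\|_{L^2}
\]
shows that $\widetilde W-\widetilde{Eh}$, extended by zero, is bounded in $\dot H^1(\R^3)$. A subsequence converges weakly there, and strongly in $L^2$ by Rellich's theorem and the uniform decay. The limit of $\widetilde W$ solves \eqref{steady} in $\R^3_+$ with datum $\gamma_{a_\infty}$, and it lies in the uniqueness class of Lemma \ref{lem:W}. Hence it is $W[\gamma_{a_\infty}]$.

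On $\p\Omega$ we have $\nabla\phi=\p_n\phi\otimes n$, and $\p_n\phi$ is tangential because $\dv\phi=0$. Thus the right-hand side of \eqref{test}, divided by $s$, equals $M(\gamma_{a_\infty})\cdot\p_n\phi(x_0)+o(1)$. Since $M(\gamma_{a_\infty})=a_\infty$, this proves \eqref{far}.
\end{proof}

\section{Removal of the slip}\label{sec:glue}

Fix $\eps\in(0,\eps_0]$, and let $\theta$ and $C_1$ be given by Lemma \ref{lem:fam}. From now on $V=V(\Omega)$.

\subsection{Ansatz and strategy}

Theorem \ref{thm:3} follows by iterating the next statement.

\begin{prop}[One step]\label{prop:step}
Let $v$ be a slip flow whose slip $g$ vanishes for $t\le t_0$, where $t_0>0$, and let $\tau>0$. For all small $\ell>0$ there is a slip flow $v_\ell$, with the same force and with slip $g_\ell$, such that $v_\ell=v$ for $t\le t_0$. As $\ell\to0$, the following hold with $C_2=C_2(\Omega,\eps)$.
\begin{enumerate}
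\item[(a)] $[g_\ell]\le\theta[g]+\tau|\p\Omega|+o(1)$.
\item[(b)] $\max_t\|v_\ell-v\|_{L^2}^2\le C_2([g]+\tau)+o(1)$.
\item[(c)] $|v_\ell-v|\le2C_0\eps\,\delta^{-1}+C\delta^{-1/2}$, with $C$ independent of $\ell$.
\item[(d)] $v_\ell\to v$ in $C^\infty_{\rm loc}(Q\setminus\supp g)$.
\item[(e)] There are finitely many points $x_i\in\p\Omega$ and positive continuous functions $r_i(t)=O(\ell^2)$ such that $\sum_ir_i(t)\le C_2([g]+\tau)+o(1)$ and
\[
\supp g_\ell\subset\bigcup_i\{(x,t):\ |x-x_i|\le r_i(t),\ (x_i,t)\in\supp g\}.
\]
\end{enumerate}
\end{prop}

In the proof, constants may depend on $v$, $\tau$, $\eps$ and the number of derivatives taken, but not on $\ell$.

Let $\{x_i\}$ be a maximal $\ell$-separated subset of $\p\Omega$. Partition $\overline\Omega$ into sets $\Omega_i$ on which $x_i$ is a nearest point of this subset. Let $s_i$ be the area of $\Omega_i\cap\p\Omega$, so that $s_i$ is comparable to $\ell^2$. With $a_i(t)=g(x_i,t)$, put
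\[
h_i=h_{x_i,s_i,a_i(t)},\qquad W_i=W[h_i],\qquad r_i(t)=2s_iR(a_i(t)),\qquad\omega_i=\omega_{x_i,r_i(t)} .
\]
The new slip and the Ansatz are
\[
g_\ell=\sum_ih_i,\qquad w=\sum_iW_i-Sg,\qquad U=v+w .
\]
The field $U$ is smooth and divergence-free. It equals $g_\ell$ on $\p\Omega$, and it equals $v$ for $t\le t_0$. Properties (a) and (e) follow from Lemma \ref{lem:fam} and \eqref{hL1}, because $\sum_is_i|g(x_i,t)|$ is a Riemann sum for $\|g(t)\|_{L^1}$. We look for $v_\ell=U+z$ with $z=0$ on $\p\Omega$.

\subsection{Error estimates}

Define $W^\sharp=W_i$ and $\omega^\sharp=\omega_i$ on $\Omega_i$, and let $\beta=w-W^\sharp$. By \eqref{om} and \eqref{Wa},
\begin{equation}\label{sharp}
|W^\sharp|\le2C_0\eps\,\omega^\sharp,\qquad|\p_t^mW^\sharp|\le C\omega^\sharp,\qquad\delta\,\omega^\sharp\le1,\qquad\int_\Omega(\omega^\sharp)^2\le C(\Omega)\sum_ir_i .
\end{equation}

\begin{lem}[Size of the corrector]\label{lem:corr}
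For all $m\ge0$ we have $|\p_t^m\beta|\le C$. Moreover, $w$ and $\beta$ tend to zero locally uniformly in $\Omega\times[0,T]$.
\end{lem}

\begin{proof}
Let $x\in\Omega_i$. For $j\ne i$ we have $|x-x_j|\ge\max\{\ell/2,\delta(x)\}$. A ball of radius $\varrho\ge\ell/2$ contains at most $C\varrho^2/\ell^2$ of the points $x_j$. Summing over dyadic shells,
\begin{equation}\label{sum}
\sum_{j\ne i}\omega_j(x)\le C\ell^2(\ell^2+\delta(x))\sum_{j\ne i}|x-x_j|^{-3}\le C\,\frac{\ell^2+\delta(x)}{\ell+\delta(x)}\le C .
\end{equation}
Together with \eqref{Wa}, this bounds $\p_t^m\beta$. In particular, $w(t)$ is bounded in $H$.

Given a divergence-free $\psi\in C_c^\infty(\Omega)$, solve $-\Delta\phi+\nabla q=\psi$ with $\phi\in\cT$. By \eqref{far} and the corresponding identity for $Sg$,
\[
\int_\Omega w\cdot\psi=-\int_\Omega w\cdot\Delta\phi=\sum_is_i\big(g(x_i,t)\cdot\p_n\phi(x_i)+o(1)\big)-\int_{\p\Omega}g\cdot\p_n\phi\longrightarrow0 .
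\]
So $w(t)\rightharpoonup0$ in $L^2$, uniformly in $t$.

On compact subsets of $\Omega$ each $W_i$ is $O(\ell^2)$. By \eqref{steady} and \eqref{local}, it is also $O(\ell^2)$ in $W^{1,4}_{\rm loc}(\Omega)$. There are $O(\ell^{-2})$ indices, so $w(t)$ is bounded in $W^{1,4}_{\rm loc}(\Omega)$. Hence $w\to0$ locally uniformly, and the same holds for $\beta=w-W^\sharp$.
\end{proof}

Since $\beta$ is bounded, it follows that $\beta\to0$ in $C_tL^2$ and that $\delta\beta\to0$ uniformly. Hence, for small $\ell$,
\begin{equation}\label{wb}
\max_t\|w\|_{L^2}^2\le C_2([g]+\tau)+o(1),\qquad\delta|w|\le3C_0\eps,\qquad\delta|\p_t^mw|\le C .
\end{equation}

\begin{lem}[Error of the Ansatz]\label{lem:err}
The field $U$ is a slip flow with force $f+\p_tw+\dv F$, where
\[
F=v\otimes w+w\otimes v+w\otimes w-\sum_iW_i\otimes W_i .
\]
For all $m\ge0$ we have $|\p_t^mw|+|\p_t^mF|\le C(1+\omega^\sharp)$, so these fields are bounded in $C_tL^2$. Moreover, $w$ and $F$ tend to zero in $C_tL^{3/2}$.
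\end{lem}

\begin{proof}
The formula for $F$ follows from \eqref{steady} for each $W_i$, and from the Stokes equations for $Sg$. On $\Omega_i$ the most singular terms cancel:
\[
w\otimes w-\sum_jW_j\otimes W_j=W^\sharp\otimes\beta+\beta\otimes W^\sharp+\beta\otimes\beta-\sum_{j\ne i}W_j\otimes W_j .
\]
The pointwise bounds now follow from \eqref{sharp}, \eqref{sum} and Lemma \ref{lem:corr}. Both $w$ and $F$ are bounded in $L^2$ and tend to zero locally uniformly, which gives the last claim.
\end{proof}

\subsection{Linear theory}

Let $Y_m$, $Y_m'$ and $Z_m$ be the spaces of functions that vanish for $t\le t_0$ and belong, respectively, to
\[
H^m(0,T;V),\qquad H^m(0,T;V'),\qquad H^m(0,T;L^4(\Omega)).
\]
We regard
\[
Lz=\p_tz-\Delta z+\dv(U\otimes z+z\otimes U)
\]
as an element of $V'$ for each time, so that the pressure drops out.

\begin{lem}[Uniform invertibility]\label{lem:lin}
For each $m\ge0$ and $\Phi\in Y_m'$, the equation $Lz=\Phi$ has a unique solution $z\in Y_m$. The norm of $L^{-1}:Y_m'\to Y_m$ is bounded independently of $\ell$.
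\end{lem}

\begin{proof}
For fixed $\ell$ the coefficients are smooth and the data vanish near $t=0$, so existence, uniqueness and regularity in time are standard. By \eqref{wb} and Hardy's inequality,
\[
\|U\otimes z\|_{L^2}\le\|v\|_{L^\infty}\|z\|_{L^2}+3C_0C_H\eps\|\nabla z\|_{L^2},\qquad\|\p_t^jU\otimes z\|_{L^2}\le C\|\nabla z\|_{L^2}.
\]
Test the equation with $z$. Since $C_0C_H\eps\le\frac1{100}$, the first inequality gives
\[
\frac d{dt}\|z\|_{L^2}^2+\|\nabla z\|_{L^2}^2\le C\|z\|_{L^2}^2+C\|\Phi\|_{V'}^2 .
\]
This proves the case $m=0$. For $m\ge1$, the field $\p_t^mz$ solves the same equation. Its right-hand side consists of $\p_t^m\Phi$ and the divergences of products of $\p_t^jU$ and $\p_t^{m-j}z$ with $1\le j\le m$. The second inequality and induction bound these terms in $Y_0'$.
\end{proof}

\subsection{The nonlinear equation}

The field $U+z$ has force $f$ exactly when
\begin{equation}\label{fix}
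z=z_0-L^{-1}\dv(z\otimes z),\qquad z_0=-L^{-1}(\p_tw+\dv F).
\end{equation}

\begin{lem}[Contraction]\label{lem:contr}
For small $\ell$, equation \eqref{fix} has a solution $z\in C^\infty(Q)$. For each $m$, this solution stays bounded in $Y_m$ and tends to zero in $Z_m$ as $\ell\to0$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:err} and \ref{lem:lin}, $z_0$ is bounded in every $Y_m$. We have $w,F\to0$ in $C_tL^{3/2}$, and $z_0$ is bounded in $C_tL^6$. So $w\otimes z_0\to0$ in $L^1$. Consequently every weak limit of $z_0$ solves the homogeneous equation linearized at $v$ and vanishes for $t\le t_0$. It is therefore zero. The embedding $Y_{m+1}\subset Z_m$ is compact, so $z_0\to0$ in $Z_m$ for every $m$.

For $m\ge1$, Lemma \ref{lem:lin} and the product rule in $H^m(0,T)$ give
\[
\|L^{-1}\dv(z\otimes z')\|_{Y_m}\le C\|z\|_{Z_m}\|z'\|_{Z_m}.
\]
As $Y_m\subset Z_m$, equation \eqref{fix} is a contraction on the ball of radius $2\|z_0\|_{Z_m}$ in $Z_m$ once $\ell$ is small, depending on $m$. The solutions found for different $m$ agree, by uniqueness in a small ball of $Z_1$. This proves the bounds.

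For fixed $\ell$, the field $z\in H^1(0,T;V)$ is a strong solution of a Navier--Stokes system with smooth lower-order coefficients and a smooth force that vanishes near $t=0$. All compatibility conditions hold, so $z$ is smooth by the classical regularity theory \cite{Te82}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $v_\ell=U+z$. We have already checked (a) and (e). Property (b) follows from \eqref{wb} and Lemma \ref{lem:contr}.

For (c), note that $|w|\le2C_0\eps/\delta+C$, so it suffices to show that $|z|\le C\delta^{-1/2}$. Fix $(x,t)$, let $d=\delta(x)$, and put $\tilde z(y)=d\,z(x+dy,t)$ on $B_{1/2}$. Then $\|\tilde z\|_{L^6}\le Cd^{1/2}$, and
\[
-\Delta\tilde z+\nabla\tilde q=-\dv\big(\widetilde U\otimes\tilde z+\tilde z\otimes\widetilde U+\tilde z\otimes\tilde z+\widetilde F\big)-\widetilde\Phi .
\]
Here $\widetilde U=dU$, $\widetilde F=d^2F$ and $\widetilde\Phi=d^3\p_t(w+z)$, all evaluated at $x+dy$. They satisfy
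\[
|\widetilde U|\le C,\qquad|\widetilde F|\le Cd,\qquad\|\widetilde\Phi\|_{L^2}\le Cd^{3/2}.
\]
Apply \eqref{local} with $m=0$, first for $p=3$ and then for $p=4$. This gives $|\tilde z(0)|\le Cd^{1/2}$, as required.

For (d), take a small ball $B$ and a time interval $I$ such that $B\times I$ has positive distance from $\supp g$. If $(x_i,t)\notin\supp g$, then $W_i$ and its time derivatives vanish at time $t$. If $(x_i,t)\in\supp g$ and $t\in I$, then $\omega_i=O(\ell^2)$ on $B$. Hence all $\p_t^mw$ are bounded on $B\times I$, and all $\p_t^mv_\ell$ are bounded in $L^\infty(I;L^6(B\cap\Omega))$. By (e), $v_\ell=0$ on $(B\cap\p\Omega)\times I$ for small $\ell$.

Differentiate the equation in time, and view it as a steady Stokes system for $\p_t^mv_\ell$. On successively smaller balls, \eqref{local} bounds all these fields in $W^{1,3}$, then in $W^{1,4}$, and then in every $W^{k,4}$. Since $v_\ell\to v$ in $L^1(Q)$, property (d) follows.
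\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}

Choose $\eps\le\eps_0$ with $5C_0\eps\le\kappa$. Let $\vartheta=(1+\theta)/2$, fix $j\ge1$, and put $\eta=1/j$. Starting from $v_0=v$, we construct slip flows $v_k$ with slips $g_k$. Write $S_k=\supp g_k$. If some $g_k$ vanishes identically, we stop and take $u^j=v_k$.

Given $v_k$, apply Proposition \ref{prop:step}, first with $\tau$ small compared with $[g_k]$ and then with $\ell$ small. Let $x_i^{k+1}$ and $r_i^{k+1}(t)$ be the points and radii from (e), and let $\underline r^{k+1}=\min_{i,t}r_i^{k+1}(t)>0$. We can arrange the following.
\begin{enumerate}
\item[(i)] $[g_{k+1}]\le\vartheta[g_k]$, and both $\max_t\|v_{k+1}-v_k\|_{L^2}^2$ and $\max_t\sum_ir_i^{k+1}(t)$ are at most $2C_2[g_k]$.
\item[(ii)] Each point of $S_{k+1}$ is within distance $2^{-k}\min\{\eta,\underline r^1,\dots,\underline r^k\}$ of a point of $S_k$ with the same time coordinate.
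\item[(iii)] All derivatives of $v_{k+1}-v_k$ up to order $k+j$ are bounded by $2^{-k}\eta$ on the set $K_k=\{P\in Q:\dist(P,S_k)\ge2^{-k}\eta\}$.
\item[(iv)] $\sup_Q\delta|v_{k+1}-v|<3C_0\eps$.
\end{enumerate}
Only (iv) needs comment. Since $v_k-v$ is bounded, (c) gives $\delta|v_{k+1}-v|\le\frac52C_0\eps$ in a boundary layer whose width does not depend on $\ell$. Outside this layer, we use (d) and the induction hypothesis.

By (i), $v_k$ converges in $C([0,T];H)$ to a field $u^j$ with $\max_t\|u^j-v\|_{L^2}^2\le C[g]$, where $C=C(\Omega,\kappa)$. The term \eqref{defect} for $v_k$ tends to zero, so $u^j$ is a weak solution. It equals $v$ for $t\le t_0$, and $|u^j-v|\le3C_0\eps/\delta$ by (iv).

Define
\[
\Sigma=\bigcap_{k}\overline{\bigcup_{m\ge k}S_m}.
\]
By (ii), $\Sigma$ lies within distance $2\eta$ of $S_0$. Again by (ii), for each $k\ge1$ all the sets $S_m$ with $m\ge k$ lie in the closed set
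\[
\bigcup_i\{(x,t):|x-x_i^k|\le2r_i^k(t)\}.
\]
So does $\Sigma$. By (i), every time slice of $\Sigma$ is $\cH^1$-null.

A point of $Q\setminus\Sigma$ has a neighbourhood that lies in $K_m$ for all large $m$. There $v_m$ converges smoothly by (iii), and it vanishes on the wall. Hence $u^j$ is almost classical. Finally, the points at distance at least $3\eta$ from $S_0$ lie in every $K_k$. There the derivatives of $u^j-v$ up to order $j$ are bounded by $2\eta$, which proves (2). \qed

\begin{remark}\label{rem:sharp}
Let $u^j$ be any weak solutions with the same force as $v$, converging to $v$ in $L^2_{\rm loc}(\Omega\times[0,T])$. Then
\[
\liminf_j\max_t\|u^j-v\|_{L^2}^2\ge2\nu[g].
\]
Indeed, we may assume that $e^j=u^j-v$ is bounded in $C_tL^2$, so that $e^j\rightharpoonup0$. Comparing \eqref{weak} with \eqref{defect} gives, for $\zeta\in C_c^\infty(0,T)$,
\[
\nu\iint\zeta\,g\cdot\p_n\phi=\lim_j\iint\zeta\,e^j\otimes e^j:\nabla\phi .
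\]
On the wall, $h=\p_n\phi$ can be any smooth tangential field, and $|e\otimes e:h\otimes n|\le\frac12|e|^2|h|$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:1}}

Take a nonzero smooth tangential field $h$ with compact support in $\Gamma\times(t_0,T]$. The field $U=v+\lambda Eh$ is a slip flow whose force is $O(\lambda)$ in every norm and vanishes for $t\le t_0$. For small $\lambda>0$, the contraction argument of Lemma \ref{lem:contr} corrects $U$ to an unforced slip flow $v^\lambda$ with slip $\lambda h$, equal to $v$ for $t\le t_0$. The correction is $O(\lambda)$ in $Y_2$, and hence in $L^\infty$ by \eqref{local}. Fix $\lambda$ so small that $\delta|v^\lambda-v|\le\kappa/2$.

Apply Theorem \ref{thm:3} to $v^\lambda$, with $\kappa/2$ in place of $\kappa$. For large $j$, the solutions $u^j$ have all the stated properties. They converge to $v^\lambda$ in $\Omega$, and $v^\lambda$ is not a weak solution because its slip is nonzero. So infinitely many of them are distinct. \qed

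\subsection{Proof of Theorem \ref{thm:2}}

Let $5C_0\eps\le\kappa$, and start from $v_0=W[h]$, where $h\ne0$ is as in Lemma \ref{lem:W} and is supported in $\Gamma$. Then $\delta|v_0|\le2C_0\eps$. We repeat the construction with all fields independent of time, replacing $Y_m$, $Y_m'$ and $Z_m$ by $V$, $V'$ and $L^4$.

Only Lemma \ref{lem:lin} needs a different argument. By (iv), $\delta|v_k|\le5C_0\eps$ at every stage. So $\delta|U|\le8C_0\eps$ by \eqref{wb}, and Hardy's inequality gives
\[
\langle Lz,z\rangle\ge(1-16C_0C_H\eps)\|\nabla z\|_{L^2}^2\ge\tfrac12\|\nabla z\|_{L^2}^2 .
\]
Thus $L:V\to V'$ is uniformly invertible by the Lax--Milgram lemma. The same inequality shows that the linearization at $v_k$ has trivial kernel, as needed in Lemma \ref{lem:contr}. The correction $z\in V$ is smooth by \eqref{local}.

The iteration gives steady almost classical weak solutions $u^j$ with $\delta|u^j|\le5C_0\eps$ and $u^j\to v_0$ locally in $\Omega$. For large $j$, the field $u^j$ is nonzero and its singular set lies in $\Gamma$. \qed

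\section{The inviscid limit}\label{sec:inv}

A slip flow needs no boundary layer, so we can approximate the Euler flow $v$ by a regular expansion.

\begin{proof}[Proof of Theorem \ref{thm:4}]
Let $v_1\in C^\infty(Q)$ solve the linearized Euler equations
\[
\p_tv_1+\dv(v\otimes v_1+v_1\otimes v)+\nabla p_1=\Delta v,\qquad\dv v_1=0,\qquad v_1\cdot n=0,\qquad v_1(0)=0 .
\]
This linear problem is solved by the energy method of \cite{Te75}. Then $U=v+\nu v_1$ is a slip flow with viscosity $\nu$ and force $\nu^2\Phi$, where $\Phi=\dv(v_1\otimes v_1)-\Delta v_1$.

Extend $v$, $v_1$ and $\Phi$ smoothly to $t\in[-1,T]$, so that they vanish for $t\le-\frac12$. A linear extension operator in time keeps $v$ and $v_1$ divergence-free and tangential. Let $z$ be the strong solution of
\[
\p_tz-\nu\Delta z+(U+z)\cdot\nabla z+z\cdot\nabla U+\nabla q=-\nu^2\Phi,\qquad\dv z=0,\qquad z|_{\p\Omega}=0,
\]
with $z(-1)=0$. Since $\nabla U$ is bounded uniformly in $\nu$, testing with $z$ gives
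\[
\max_t\|z\|_{L^2}^2+\nu\int\|\nabla z\|_{L^2}^2\,dt\le C\nu^4
\]
on the interval of existence. Testing with the Stokes operator applied to $z$ gives
\[
\frac d{dt}\|\nabla z\|_{L^2}^2\le C\nu^{-3}\|\nabla z\|_{L^2}^6+C\nu^{-1}\|\nabla z\|_{L^2}^2+C\nu^3 .
\]
As long as $\|\nabla z\|_{L^2}^2\le\nu$, these two estimates imply $\|\nabla z\|_{L^2}^2\le C\nu^2$. Hence, for small $\nu$, the solution exists and is smooth up to time $T$.

Now $U+z$ is a slip flow on $[-1,T]$ whose force vanishes for $t\ge0$. Its slip is bounded uniformly in $\nu$ and vanishes for $t\le-\frac12$. Theorem \ref{thm:3}, with $\kappa=1$, gives an almost classical weak solution within $C\nu^{1/2}$ of $U+z$ in $C_tL^2$. Its restriction to $[0,T]$ is the required $u^\nu$.
\end{proof}

\appendix

\section{The cubic term}\label{app}

Recall the functional $J$ from \eqref{J}.

\begin{prop}[Logarithmic gain]\label{prop:log}
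Let $0\le\varphi\in C_c^\infty(\R)$ with $\int\varphi=1$, and let $\rho_L(x)=\varphi(x_1)\varphi(x_2/L)$. Then
\[
J(\rho_L)=\frac{L\log L}{96\pi^2}\int\varphi^3+O(L)\qquad\text{as }L\to\infty .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a trilinear formula.} For $\eta>0$, let $Z_\eta\in V(\R^3_+)$ be the field with Fourier transform $\hat\rho\,\mathbf d\,\mathbf 1_{\{k>\eta\}}$. By Lemma \ref{lem:sym}, it solves the Stokes system with a right-hand side $f_\eta$ that converges to $A_3e_1+A_1e_3$ in $L^2$ as $\eta\to0$. Since $B\in V(\R^3_+)\cap L^2$,
\[
\int f_\eta\cdot B=\int\nabla Z_\eta:\nabla B=\int A\otimes A:\nabla Z_\eta .
\]
For $\xi^1+\xi^2+\xi^3=0$, write $\xi^j=(p_j,q_j)=k_j(c_j,s_j)$ and $\Lambda=k_1+k_2+k_3$, and set
\[
\Theta=\int_0^\infty\mathbf a(\xi^1,y)\otimes\mathbf a(\xi^2,y):\nabla\mathbf d(\xi^3,y)\,dy .
\]
By \eqref{a} and \eqref{d}, $|\Theta|\le C/(k_3\Lambda)$, which is locally integrable. Letting $\eta\to0$, we obtain
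\begin{equation}\label{tri}
J(\rho)=(2\pi)^{-4}\iint\Theta\,\hat\rho(\xi^1)\hat\rho(\xi^2)\hat\rho(\xi^3)\,dp\,dq .
\end{equation}
Here $dp=dp_1\,dp_2$ and $dq=dq_1\,dq_2$. Both measures are invariant under permutations of the three indices.

\smallskip
\emph{Step 2: reduction to planar frequencies.} By \eqref{d},
\[
\nabla\mathbf d=\frac{is}{4k}e^{-ky}\,e_2\otimes e_3+y\,\mathcal P(c,s,ky)\,e^{-ky},
\]
where $\mathcal P$ is a matrix of polynomials. Split $\Theta=\Theta'+\Theta''$ accordingly. By \eqref{a},
\[
|\Theta'|\le C\,\frac{|s_1|k_1k_2|s_3|}{k_3\Lambda^3}\le C\,\frac{|q_1|}{p_1^2+q_1^2}\,\frac{|q_3|}{p_3^2+q_3^2},
\]
so that $\int|\Theta'|\,dp\le C$. The term $\Theta''$ is $\Lambda^{-2}$ times a polynomial in the variables $c_j$, $s_j$ and $k_j/\Lambda$. Let $\Theta_0(p)$ be its value at $q=0$, and put
\[
P=\sum_j|p_j|,\qquad\mu=\sum_j|q_j| .
\]
On $\{P<\mu\}$ we have $|\Theta''|\le C\mu^{-2}$, and this set has area $O(\mu^2)$. On $\{P\ge\mu\}$,
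\[
|\Theta''-\Theta_0|\le CP^{-2}\sum_j|s_j|\le CP^{-2}\sum_j\min\{1,\mu/|p_j|\}.
\]
The integral of the $j$-th term over $\{P\ge\mu\}$ is at most
\[
C\int_\R\frac{\min\{1,\mu/|p_j|\}}{\mu+|p_j|}\,dp_j\le C .
\]
Therefore
\begin{equation}\label{red}
\int\big|\Theta-\Theta_0\mathbf 1_{\{P\ge\mu\}}\big|\,dp\le C,\qquad\text{uniformly in }q .
\end{equation}

\smallskip
\emph{Step 3: the planar kernel.} For $\xi=(p,0)$ let $\sigma=\operatorname{sgn}p$ and $x=x_1$. The fields $\mathbf a\,e^{ipx}$ and $\mathbf d\,e^{ipx}$ equal $(\psi_y,0,-\psi_x)$ and $(\chi_y,0,-\chi_x)$, where
\[
\psi=y\,e^{ipx-ky},\qquad\chi=-\frac{i\sigma}{12}\,y^3e^{ipx-ky},\qquad\Delta\psi=-2k\,e^{ipx-ky}.
\]
For planar fields $A$ and $Z$ with stream functions $\psi$ and $\chi$, where $\chi=\chi_y=0$ at $y=0$, two integrations by parts give
\[
\int A\otimes A:\nabla Z=\int\chi\,(\psi_y\Delta\psi_x-\psi_x\Delta\psi_y).
\]
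Hence, up to symmetrization in the indices $1$ and $2$, the kernel $\Theta_0$ equals
\[
-\frac{\sigma_3k_2^2}{6}\int_0^\infty y^3\big[\sigma_2+(\sigma_1-\sigma_2)k_1y\big]e^{-\Lambda y}\,dy=-\frac{k_2^2}{\Lambda^4}\Big[\sigma_2\sigma_3+\frac{4k_1}{\Lambda}\sigma_3(\sigma_1-\sigma_2)\Big].
\]
This expression is even in $p$ and homogeneous of degree $-2$. We sum it over the six orderings of $(\alpha,\beta,-1)$, where $\alpha,\beta>0$ and $\alpha+\beta=1$, so that $\Lambda=2$. The pairs of orderings with $-1$ in the third, second and first place contribute, respectively,
\[
\frac{\alpha^2+\beta^2}{16},\qquad-\frac2{16},\qquad\frac{3(\alpha^2+\beta^2)}{16}.
\]
The total is $(\alpha-\beta)^2/8$. The plane $p_1+p_2+p_3=0$ consists of six sectors, determined by the signs of the $p_j$. So, for $\mu<1$,
\begin{equation}\label{c0}
\int_{\mu\le P\le1}\Theta_0\,dp=\log\frac1\mu\,\int_0^1\frac{(2\alpha-1)^2}{8}\,d\alpha=\frac1{24}\log\frac1\mu .
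\end{equation}

\smallskip
\emph{Step 4: conclusion.} We have $\hat\rho_L(p,q)=L\hat\varphi(p)\hat\varphi(Lq)$. The product $\prod_j\hat\varphi(p_j)$ equals $1+O(P)$ and decays rapidly, while $|\Theta_0|\le CP^{-2}$. By \eqref{red} and \eqref{c0},
\[
\int\Theta\prod_j\hat\varphi(p_j)\,dp=\frac1{24}\log_+\frac1\mu+O(1).
\]
Insert this in \eqref{tri} and substitute $q=q'/L$. Then $\log_+(1/\mu)=\log L+O(|\log\mu'|)$, where $\mu'=\sum_j|q_j'|$. Since $\int\prod_j\hat\varphi(q_j')\,dq'=(2\pi)^2\int\varphi^3$, the proposition follows.
\end{proof}

\end{document}
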